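\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\DM}{\overline{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\se}{\mathrm{se}}
\newcommand{\gw}{\mathrm{gw}}
\newcommand{\dbar}{\overline{\partial}}

\title{Geometric Transversality in Gromov--Witten Theory\\ without Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

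\begin{document}
\maketitle

\begin{abstract}
The Gromov--Witten classes of an arbitrary closed symplectic manifold are constructed, in every genus, from Hamiltonian perturbations of the Cauchy--Riemann equation. The Donaldson hypersurface used by Cieliebak--Mohnke and Gerstenberger is replaced by a smooth incidence condition imposed jointly on the additional marked points. By obstruction theory, every tame almost complex structure admits such a condition that forces all domains to be stable. For a generic small perturbation the whole compactified moduli space is then regular. It is a closed oriented manifold and represents a multiple of the virtually defined Gromov--Witten class. For an integral symplectic form and curves of area $d$ the construction works over $\Z[1/d!]$, and no smaller ring is possible.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic manifold, $J$ an $\omega$-tame almost complex structure, $A\in H_2(X;\Z)$, and let $2g-2+n>0$. Gromov--Witten theory assigns a class in $H_*(\DM_{g,n}\times X^n;\Q)$ to the compact space of stable $J$-holomorphic maps of genus $g$ with $n$ marked points in class $A$. The most direct way to obtain such a class, due to Ruan and Tian \cite{RT}, is to add to the Cauchy--Riemann equation a term defined on the universal curve. Such a term vanishes on the spheres that are contracted when the domain is stabilised. Multiple covers on these spheres cannot be made regular, so the method requires $X$ to be semipositive. The general case is usually treated by virtual techniques \cite{FO,LT,Par,HWZ,HS}.

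Cieliebak and Mohnke \cite{CM} showed that in genus $0$, for integral $[\omega]$, domain-dependent perturbations suffice. They stabilise the domain by marking its $\ell$ intersection points with a Donaldson hypersurface $Y$, obtain a pseudocycle, and divide by $\ell!$. Qin \cite{Qin} identified the result with the class defined by Kuranishi structures. Gerstenberger \cite[Theorem 1.1]{Ger} and Ionel and Parker \cite{IP} extended the method to higher genus. There a new difficulty appears: the perturbations have to preserve $Y$, so components of positive genus inside $Y$ persist, and one is counting curves relative to $Y$. Tehrani and Zinger \cite{TZ} showed that, for $A\neq0$ and $Y$ of large degree, the relative invariants divided by $\ell!$ equal the absolute ones if $g\le1$ or $\dim_\R X\ge10$. For $X=\PP^1$ and $X=\PP^4$ they gave examples in which these numbers depend on the degree of $Y$. The independence of $Y$ asserted in \cite{Ger} therefore cannot be expected without restrictions, and \cite{IP} assumes $g\le1$ or $\dim_\R X\ge12$.

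This article keeps the families of curves and the type of perturbation used in \cite{Ger}, but dispenses with the hypersurface. Fix a regular family $\Sigma\to M$ of stable curves of type $(g,n)$ over a projective manifold, and let $\Sigma^\ell\to M^\ell$ be the associated family with $\ell$ additional marked points (Section \ref{S:families}). In \cite{Ger}, the stabilised domain and the values at the additional points are required to lie in $M^\ell\times Y^\ell$. Here this product is replaced by a submanifold
\[
Z\subseteq M^\ell\times X^\ell
\]
of real codimension $2\ell$, which is not required to be complex or symplectic. Its \emph{degree} $N$ is the signed number of ways to place $\ell$ points on a smooth curve in class $A$ so that the condition $Z$ holds. For a Hamiltonian perturbation $H$ on $\Sigma^\ell\times X$, let $\cM(Z,J,H)$ be the compact space of all stable perturbed maps that satisfy $Z$. It comes with a map $\gw$ to $M\times X^n$. Put
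\begin{equation}\label{E:dim}
m:=\dim_\C(X)(2-2g)+2c_1(A)+\dim_\R(M).
\end{equation}
The main results, stated in full in Section \ref{S:statements}, can be summarised as follows.

\begin{theorem}\label{T:summary}
Let $(X,\omega)$ be any closed symplectic manifold, $J$ any $\omega$-tame almost complex structure and $A\in H_2(X;\Z)$.
\begin{enumerate}
\item[a)] There are $\ell\ge0$ and a closed oriented submanifold $Z\subseteq M^\ell\times X^\ell$ of codimension $2\ell$ and degree $N>0$ such that, for all small $H$, every element of $\cM(Z,J,H)$ has stable domain. For generic small $H$, every stratum of $\cM(Z,J,H)$ is cut out transversely, and $\cM(Z,J,H)$ is a closed oriented smooth manifold of dimension $m$.
\item[b)] The class $N^{-1}\gw_*[\cM(Z,J,H)]\in H_m(M\times X^n;\Q)$ does not depend on $\ell$, $Z$, $J$ or $H$, and is invariant under deformations of $\omega$.
\item[c)] If $M\to\DM_{g,n}$ is generically finite of degree $\delta>0$, then this class pushes forward to $\delta$ times the Gromov--Witten class defined by global Kuranishi charts in \cite{HS}.
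\item[d)] If $[\omega]$ is integral and $d=\omega(A)\ge0$, then $N$ can be taken to be a power of $d!$, and the class is well defined with coefficients in $\Z[1/d!]$. For no $d$ can this ring be replaced by a smaller subring of $\Q$.
\end{enumerate}
\end{theorem}

Compared with \cite{Ger}, the form $\omega$ need not be integral, $J$ is arbitrary, there is no exceptional range of dimensions, and the pseudocycle becomes a closed manifold. The construction also applies to symplectic fibrations, where fibrewise hypersurfaces need not exist (Theorem \ref{T:fibrations}). It uses neither Donaldson's theorem nor positivity of intersections. Gluing is not needed to define the class or to prove its invariance; it enters in the smooth structure across the nodal strata and, through \cite{HS}, in c). The price is that $\ell$ comes from a compactness argument. It depends on $J$, $A$, $g$ and $n$, and no bound on it is claimed.

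The idea is the following. Suppose that $[\omega]=c_1(L)$ and $d=\omega(A)$. On a curve $u\colon C\to X$, choose $d$ points one after the other, asking the $i$-th to be a zero of a section of $u^*L\otimes\cO(-p_1-\dots-p_{i-1})$. On a curve of area $x$ the signed number of choices is
\[
x(x-1)\cdots(x-d+1).
\]
This is $d!$ for $x=d$ and zero for every integer $0\le x<d$. If the domain of a stable map is unstable, then the part that survives stabilisation has area less than $d$. The configurations lying entirely on that part therefore count to zero, and the sections can be changed so that there are none. At least one new point then falls on a contracted component. Finitely many repetitions stabilise the given curve and all nearby curves, and finitely many such conditions, imposed together, stabilise every curve.

Stabilising locally in the moduli space is standard in the virtual theories \cite{FO,LT,Par}, and the bundle $u^*L$ is central to the global charts of \cite{AMS,HS}. The point here is that each local choice extends to a condition on all curves in class $A$ with constant nonzero degree, so that nothing has to be patched. Comparing two choices by imposing both at once is an idea from \cite{CM}.

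Sections \ref{S:families} and \ref{S:moduli} set up the moduli spaces, and Section \ref{S:constraints} introduces the incidence conditions. Section \ref{S:statements} contains the precise statements and Section \ref{S:details} their proofs.

\section{Families of curves with additional marked points}\label{S:families}

The symbol $\DM_{g,n}$ denotes the Deligne--Mumford orbifold. A holomorphic family $\Sigma\to M$ of stable curves of type $(g,n)$ over a complex manifold is \emph{regular} \cite[Section 12]{RS} if, near every point of $M$, the smoothing parameters of the nodes are part of a coordinate system. Equivalently, the map $\upsilon\colon M\to\DM_{g,n}$ is transverse to the strata given by the topological type of the curve. The total space $\Sigma$ is then smooth. Throughout, a regular family with $M$ connected and projective is fixed.

If $\upsilon$ is generically finite, its \emph{degree} is the number of pairs consisting of a point $b\in M$ and an isomorphism of $\Sigma_b$ with a given general curve. Families of positive degree exist, by the argument of Kresch and Vistoli \cite{KV}.

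\begin{lemma}
There is a regular family over a connected projective manifold for which $\upsilon$ is generically finite and surjective.
\end{lemma}
\begin{proof}
Let $V\to\DM_{g,n}$ be the bundle with fibre $H^0(C,\omega_C(z_1+\dots+z_n)^{\otimes3})$. The automorphisms of the marked curve act faithfully on this fibre. Take $k>3g-3+n$ and $P:=\PP((\cO\oplus V)^{\oplus k})$, with fibre dimension $f$. A nontrivial automorphism has at least two eigenvalues on $\cO\oplus V$, so the locus of points of $P$ with nontrivial isotropy has codimension at least $k$, hence dimension less than $f$. The coarse space of $P$ is projective, because that of $\DM_{g,n}$ is and a power of $\cO_P(1)$ descends. The intersection of $f$ general hyperplane sections misses the isotropy locus, has dimension $3g-3+n$ and meets every fibre. By Bertini's theorem it is smooth and transverse to the preimages of the strata. Take a component that surjects onto $\DM_{g,n}$.
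\end{proof}

For $\ell\ge0$ put $M^\ell:=M\times_{\DM_{g,n}}\DM_{g,n+\ell}$ and $\Sigma^\ell:=M^{\ell+1}$. Then $\Sigma^\ell\to M^\ell$ is a regular family of type $(g,n+\ell)$ over a projective manifold; see \cite[Lemma 2.1]{Ger}. Its additional marked points are disjoint divisors $T_1,\dots,T_\ell\subseteq\Sigma^\ell$. The curves with $\nu$ nodes form a submanifold of $M^\ell$ of complex codimension $\nu$, called a \emph{stratum}. The additional points can be permuted, and any subset of them can be forgotten. The forgetful maps send connected components of strata submersively to strata, and they identify a smooth fibre of $\Sigma^\ell$ with the corresponding fibre downstairs.

Points will also be added to a fixed marked nodal curve $C$ that need not be stable. Let $C[k]$ be the space of marked nodal curves $C'$ with $k$ further marked points and a contraction $C'\to C$, in which every contracted component is a sphere with at least three special points. Thus $C[1]=C$, and $C[k+1]$ is the universal curve over $C[k]$. The space $C[k]$ is a projective variety of pure dimension $k$, with a finite stratification by complex manifolds according to the topological type of $C'$. The strata of dimension $k$ parametrise $k$ distinct non-special points on $C$ itself. Such configurations will be called \emph{plain}.

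\section{The moduli spaces and their compactification}\label{S:moduli}

\subsection{Perturbed stable maps}

Let $\cH^\ell$ be the space of smooth sections of the pullback of $T^*\Sigma^\ell$ to $\Sigma^\ell\times X$, with the $C^\infty$-topology. An element $H\in\cH^\ell$ is a $1$-form on $\Sigma^\ell$ with values in $C^\infty(X)$. Write $X_H$ for the corresponding $1$-form with values in Hamiltonian vector fields. It defines an almost complex structure
\[
J^H(\zeta,v):=\bigl(j\zeta,\;Jv+JX_{H(\zeta)}-X_{H(j\zeta)}\bigr)
\]
on $\Sigma^\ell\times X$. This structure is tamed by the sum of $\omega$ and a large multiple of a K\"ahler form on $\Sigma^\ell$.

\begin{defn}
The space $\bM^\ell(J,H)$ consists of the isomorphism classes of tuples $w=(C,b,\phi,u)$ of the following kind. Here $C$ is a connected nodal curve of genus $g$ with marked points $z_1,\dots,z_{n+\ell}$, and $b\in M^\ell$. The map $\phi\colon C\to\Sigma^\ell_b$ is the stabilisation of $C$ followed by an isomorphism of marked curves. The map $u\colon C\to X$ represents $A$, and $(\phi,u)$ is a stable $J^H$-holomorphic map; in particular
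\begin{equation}\label{E:CR}
(du+\phi^*X_H)^{0,1}=0 .
\end{equation}
The element $w$ is \emph{domain-stable} if $\phi$ is an isomorphism.
\end{defn}

Since stabilisation is continuous in families, $\bM^\ell(J,H)$ is a closed subset of a space of stable maps of fixed area to $\Sigma^\ell\times X$. By Gromov's theorem it is compact and metrisable, and the union of these spaces over a compact set of data $(\omega,J,H)$ is compact. Domain-stability is an open condition in this union. With $W^\ell:=M^\ell\times X^\ell$ there are continuous maps
\begin{align*}
\se&\colon\bM^\ell(J,H)\to W^\ell, & w&\mapsto(b,u(z_{n+1}),\dots,u(z_{n+\ell})),\\
\gw&\colon\bM^\ell(J,H)\to M\times X^n, & w&\mapsto(\bar b,u(z_1),\dots,u(z_n)),
\end{align*}
where $\bar b$ is the image of $b$ in $M$.

Let $H\in\cH^\ell$, and denote its pullback to $\Sigma^{\ell+k}$ by $\pi^*H$. Forgetting $k$ points defines a continuous map
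\[
\bM^{\ell+k}(J,\pi^*H)\to\bM^\ell(J,H),
\]
compatible with $\se$ and $\gw$. The preimages of $w=(C,b,\phi,u)$ are called its \emph{lifts}. They are parametrised by $C[k]$, up to the automorphisms of $w$, and $\se\colon C[k]\to W^{\ell+k}$ is smooth on each stratum. If $C$ is stable, so is every curve in $C[k]$. Hence
\begin{equation}\label{E:lift}
\text{every lift of a domain-stable element is domain-stable.}
\end{equation}

\subsection{Fundamental classes}

The following is a variant of the thin compactifications of \cite{IPthin}. A \emph{thin space} of dimension $e$ is a locally compact separable metrisable space $T$ with a finite filtration by closed sets $T=T^{(0)}\supseteq T^{(1)}\supseteq\cdots$ such that each stratum $T^{(\nu)}\setminus T^{(\nu+1)}$ is a smooth manifold of dimension $e-2\nu$, and the top stratum $T^\circ$ is oriented.

Homology means Borel--Moore homology, which for closed manifolds is ordinary homology. Its exact sequence for closed subsets and its cap products with supports \cite[Chapter IX]{Ive} are used freely. By induction over the filtration, $T^{(1)}$ has no homology above degree $e-2$. So restriction is an isomorphism
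\begin{equation}\label{E:top}
H_e(T)\cong H_e(T^\circ),
\end{equation}
and $T$ has a fundamental class $[T]$. For a continuous section $\sigma$ of an oriented bundle of rank $k$, the cap product of $[T]$ with the pullback of the Thom class is denoted by $[T,\sigma]\in H_{e-k}(\sigma^{-1}(0))$. It depends only on a neighbourhood of $\sigma^{-1}(0)$, and its image in $H_{e-k}(T)$ is the cap product with the Euler class.

\begin{lemma}\label{L:thin}
\begin{enumerate}
\item[a)] If $\sigma$ is smooth and transverse to zero on every stratum, then $\sigma^{-1}(0)$ is thin and $[T,\sigma]=[\sigma^{-1}(0)]$.
\item[b)] Let $t\colon T\to\R$ be continuous and smooth on each stratum, with $0$ and $1$ as regular values. Then $[t^{-1}(0),\sigma]$ and $[t^{-1}(1),\sigma]$ have the same image in the homology of $\sigma^{-1}(0)\cap t^{-1}([0,1])$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{E:top} for $\sigma^{-1}(0)$, a) can be checked on the top stratum, where it is the usual property of the Thom class. By a), both classes in b) equal the cap product of $[T,\sigma]$ with the pullback of the generator of $H^1(\R,\R\setminus[0,1])$, up to the same sign.
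\end{proof}

\section{Constraints and regularity}\label{S:constraints}

\begin{defn}\label{D:constraint}
A \emph{constraint of length $\ell$} is a smooth section $s$ of a bundle $E=\Lambda_1\oplus\dots\oplus\Lambda_\ell$ over $W^\ell$ with $\Lambda_i=K_i\otimes L_i$. Here $K_i$ is pulled back from a complex line bundle on $M^i=\Sigma^{i-1}$, and $L_i$ from a complex line bundle on the $i$-th factor $X$. Its \emph{degree} is
\[
N(s):=\prod_{i=1}^\ell\bigl(\deg K_i+c_1(L_i)(A)\bigr),
\]
where $\deg K_i$ is the degree on a fibre of $\Sigma^{i-1}\to M^{i-1}$. With $Z:=s^{-1}(0)$, put
\[
\cM(s,J,H)=\cM(Z,J,H):=\se^{-1}(Z)\subseteq\bM^\ell(J,H).
\]
\end{defn}

Only the bundle is split: each component of $s$ may depend on all coordinates of $W^\ell$. For a smooth curve $u\colon C\to X$ in class $A$, integrating over the fibres of $C[\ell]\to C[\ell-1]\to\cdots$ shows that $N(s)$ is the Euler number of $\se^*E$ on $C[\ell]$.

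The \emph{product} $s\times s'$ of constraints of lengths $\ell$ and $\ell'$ imposes $s$ on the first $\ell$ and $s'$ on the last $\ell'$ additional points. It is the direct sum of the pullbacks of $s$ and $s'$ under the two forgetful maps from $W^{\ell+\ell'}$. It is again a constraint, of degree $N(s)N(s')$.

\begin{defn}
A triple $(s,J,H)$ is \emph{admissible} if every element of $\cM(s,J,H)$ is domain-stable. The constraint $s$ is \emph{stabilising for $J$} if $(s,J,0)$ is admissible. An admissible triple is \emph{regular} if at every point $(b,u)$ of $\cM(s,J,H)$ the linearisation of the pair of equations \eqref{E:CR} and $s\circ\se=0$ is surjective. Here $b$ varies in its stratum, and $u$ varies by $W^{1,p}$-sections of $u^*TX$ that are continuous at the nodes, for a fixed $p>2$.
\end{defn}

In the next lemma the form $\omega$ may vary together with $J$, as long as it tames $J$.

\begin{lemma}\label{L:generic}
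Fix $\ell$ and $E$.
\begin{enumerate}
\item[a)] The admissible triples form an open set.
\item[b)] Let $s$ be transverse to zero on the product of each stratum of $M^\ell$ with $X^\ell$. Then, among the $H$ for which $(s,J,H)$ is admissible, a residual set gives regular triples. In particular, regular triples are dense among admissible ones.
\item[c)] For a regular triple, $\cM(s,J,H)$ is a compact thin space of dimension $m$.
\item[d)] There is a unique locally constant function $c$ on the admissible triples, with values in $H_m(M\times X^n;\Z)$, such that $c(s,J,H)=\gw_*[\cM(s,J,H)]$ for regular triples.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Let a sequence of non-admissible triples converge, and choose for each an element that satisfies the constraint and is not domain-stable. A subsequence converges, and both properties pass to the limit.

b) This is the standard argument, for which see \cite[Section 8.3]{MS} and, for varying domains, \cite[Section 3]{Ger}. Let $(b,u)$ be a domain-stable solution and $D_u$ the linearisation of \eqref{E:CR} in $u$. Consider
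\[
(\xi,h)\mapsto D_u\xi+X_h^{0,1}(u),\qquad h\in\cH^\ell,
\]
on sections $\xi$ vanishing at all special points. Its image is closed and of finite codimension. A nonzero element of the annihilator is smooth away from the special points, and nonzero at some non-special point $z$. The graph of $u$ is embedded in $\Sigma^\ell\times X$, so some $h$ supported near $(z,u(z))$ pairs nontrivially with this element, a contradiction. Thus the operator is onto. The universal moduli space over each stratum is therefore a manifold on which $\se$ is a submersion to the product of that stratum with $X^\ell$. The Sard--Smale theorem gives the first claim. The hypothesis on $s$ holds generically by Sard's theorem, which gives the second.

c) By Riemann--Roch, the solutions of \eqref{E:CR} with $\nu$ nodes have expected dimension $m+2\ell-2\nu$, and the constraint lowers this by $2\ell$. The top stratum is oriented by the usual orientation of the determinant line of $D_u$ and the complex structures on $M^\ell$ and $E$.

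d) Join two regular triples by a path of admissible ones, extended constantly outside $[0,1]$. As in b), a small perturbation of $s_t$ and $H_t$ for $0<t<1$ makes the union of the spaces $\cM(s_t,J_t,H_t)$ a thin space of dimension $m+1$. It is proper over $\R$. Lemma \ref{L:thin} b), for the bundle of rank $0$, shows that the two classes agree. The admissible triples form a locally path-connected space, so the claim follows from b).
\end{proof}

By c), the restriction of $\gw$ to the smooth curves is a pseudocycle in the sense of \cite[Section 6.5]{MS}, as in \cite{Ger}.

\section{Definition of the class and statements of the main theorems}\label{S:statements}

The forms taming $J$ are an open convex cone in the space of closed $2$-forms. So there is always a symplectic form $\Omega$ that tames $J$ and has integral cohomology class. If $[\omega]$ is integral one can take $\Omega=\omega$.

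\begin{theorem}\label{T:existence}
Let $\Omega$ be such a form and $d:=\max\{\Omega(A),0\}$. There is a constraint that is stabilising for $J$ and whose degree is a power of $d!$.
\end{theorem}

\begin{theorem}\label{T:independence}
Let $s$ be stabilising for $J$, with $N(s)\ne0$. Then
\[
\gw_\Sigma(X,A):=N(s)^{-1}c(s,J,0)\in H_m(M\times X^n;\Q)
\]
is independent of $s$ and $J$ and invariant under deformations of $\omega$. If $[\omega]$ is integral and $d=\omega(A)\ge0$, the same formula defines a class in $H_m(M\times X^n;\Z[1/d!])$ that is independent of $J$ and of the stabilising constraint $s$ with $N(s)$ invertible in $\Z[1/d!]$.
\end{theorem}

\begin{theorem}\label{T:smooth}
For a regular triple, $\cM(s,J,H)$ has the structure of a closed oriented smooth manifold of dimension $m$ for which $\gw$ is smooth.
\end{theorem}

\begin{theorem}\label{T:comparison}
Let $\upsilon\colon M\to\DM_{g,n}$ be generically finite of degree $\delta>0$. Then
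\[
(\upsilon\times\mathrm{id})_*\,\gw_\Sigma(X,A)=\delta\cdot\mathrm{GW}_{g,n,A}(X),
\]
where $\mathrm{GW}_{g,n,A}(X)\in H_*(\DM_{g,n}\times X^n;\Q)$ is the class defined in \cite{HS}.
\end{theorem}

By \cite{Hir}, these classes therefore satisfy the Kontsevich--Manin axioms, and agree with those of \cite{RT} when $X$ is semipositive.

\begin{proposition}\label{P:sharp}
Let $p\le d$ be a prime and $k\ge1$. There are a projective manifold with an integral K\"ahler form $\omega$ and a class $A$ with $\omega(A)=d$ for which some three-point genus $0$ invariant with integral insertions has denominator divisible by $p^k$.
\end{proposition}

So every prime $p\le d$ has to be inverted, and the exponent in Theorem \ref{T:existence} cannot be bounded in terms of $d$ alone.

These statements imply Theorem \ref{T:summary}. Take $s$ from Theorem \ref{T:existence} and perturb it slightly so that the hypothesis of Lemma \ref{L:generic} b) holds. By Lemma \ref{L:generic} a) and d), $(s,J,H)$ is admissible and $c(s,J,H)=c(s,J,0)$ for all small $H$. The submanifold in Theorem \ref{T:summary} is $Z=s^{-1}(0)$.

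\begin{theorem}\label{T:fibrations}
Let $X\to B$ be a smooth fibre bundle with closed fibres over a closed oriented manifold, and let $\omega$ be a closed $2$-form on $X$ that is symplectic on the fibres. Let $J$ be a fibrewise tame almost complex structure and $A\in H_2(X;\Z)$. Then Lemma \ref{L:generic} and Theorems \ref{T:existence} and \ref{T:independence} hold for curves in the fibres. Powers of $X$ are replaced by fibre powers over $B$, the dimension and $c_1$ in \eqref{E:dim} are those of the vertical tangent bundle, and $\dim_\R B$ is added to $m$.
\end{theorem}

An example is the twistor fibration $\PP^3\to S^4$ with the Fubini--Study form. A nonempty fibrewise hypersurface would be a covering of $S^4$, hence a union of sections. There is no section, because $S^4$ has no almost complex structure.

\section{Details of the proofs}\label{S:details}

\subsection{Existence of stabilising constraints}

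If $\Omega(A)\le0$, every stable $J$-holomorphic map in class $A$ is constant, hence domain-stable, and the constraint of length $0$ will do. So let $d=\Omega(A)\ge1$, and choose a line bundle $L\to X$ with $c_1(L)=[\Omega]$. In this subsection $\bM^\ell:=\bM^\ell(J,0)$.

Points are added in blocks of $d$. For $\ell\ge0$ define a bundle of rank $d$ over $W^{\ell+d}$ by
\begin{equation}\label{E:block}
E_\ell:=\bigoplus_{i=1}^d\Lambda_{\ell+i},\qquad
\Lambda_{\ell+i}:=\cO(-T_{\ell+1}-\dots-T_{\ell+i-1})\otimes L .
\end{equation}
The first factor is pulled back from $\Sigma^{\ell+i-1}=M^{\ell+i}$, and $L$ from the $(\ell+i)$-th copy of $X$. This block contributes the factor $d(d-1)\cdots1=d!$ to the degree. The next lemma is the main step.

\begin{lemma}\label{L:key}
Let $\cF\subseteq\bM^\ell$ be a finite set. There is a smooth section $\sigma$ of $E_\ell$ with the following properties. Let $\cF'\subseteq\bM^{\ell+d}$ be the set of lifts of elements of $\cF$ at which $\sigma\circ\se$ vanishes.
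\begin{enumerate}
\item[a)] The set $\cF'$ is finite and consists of plain lifts.
\item[b)] If $w=(C,b,\phi,u)\in\cF$ is not domain-stable, then every lift of $w$ in $\cF'$ has at least one of its $d$ new points on a component of $C$ contracted by $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the set to be avoided.}
Let $\cF^-\subseteq\cF$ consist of the elements that are not domain-stable, and let $w=(C,b,\phi,u)\in\cF^-$. Each irreducible component $S$ of $\Sigma^\ell_b$ is the image of exactly one component of $C$. Restricting $u$ gives a $J$-holomorphic map $u_S$ on the normalisation of $S$, whose $\Omega$-area is an integer $d_S\ge0$. The curve $C$ has an unstable sphere. This sphere is contracted by $\phi$, so $u$ is not constant on it. Hence
\begin{equation}\label{E:deficit}
\sum_S d_S<d .
\end{equation}

For each of the finitely many points $b$ and components $S$ that occur, let $S^\circ\subseteq S$ be the complement of the following points:
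\begin{itemize}
\item the special points;
\item the images of the contracted components of all elements of $\cF^-$ over $b$;
\item the points where $u_S=u'_S$, for all pairs of elements of $\cF^-$ over $b$ whose maps $u_S$ and $u'_S$ are not identical.
\end{itemize}
The last set is finite by the Carleman similarity principle \cite[Section 2.3]{MS}. So $S^\circ$ is a connected surface.

For a tuple $\mathbf S=(S_1,\dots,S_d)$ of components of $\Sigma^\ell_b$, repetitions allowed, let $O_{\mathbf S}$ be the set of tuples of distinct points $p_i\in S_i^\circ$. This is a connected complex manifold of dimension $d$, and an open subset of the fibre of $M^{\ell+d}\to M^\ell$ over $b$. For $w\in\cF^-$ with $\se(w)=(b,x)$, put
\[
V_{w,\mathbf S}:=\{(p,x,u_{S_1}(p_1),\dots,u_{S_d}(p_d))\mid p\in O_{\mathbf S}\}\subseteq W^{\ell+d}.
\]
Being a graph, this is an embedded copy of $O_{\mathbf S}$. By the choice of the $S^\circ$, any two of these finitely many submanifolds are equal or disjoint. Let $K$ be the union of their closures. The part of $K$ over $O_{\mathbf S}$ is a finite disjoint union of graphs, so each $V_{w,\mathbf S}$ is open in $K$.

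One can also regard $O_{\mathbf S}$ as a Zariski open subset of an irreducible component $Y$ of $C[d]$, and the closure of $V_{w,\mathbf S}$ is $\se(Y)$. Consequently the complement $K'$ of all the $V_{w,\mathbf S}$ in $K$ is covered by finitely many smooth images of manifolds of real dimension at most $2d-2$.

\emph{Step 2: the Euler numbers vanish.}
Fix $w$ and $\mathbf S$. For $0\le i\le d$, let $Y_i\subseteq C[i]$ be the closure of the set of distinct points $p_1\in S_1^\circ,\dots,p_i\in S_i^\circ$. It is an irreducible projective variety of dimension $i$, and $Y_d=Y$. The general fibre of the forgetful map $f_i\colon Y_i\to Y_{i-1}$ is the component of $C$ over $S_i$. On this fibre $L$ has degree $d_{S_i}$. For $j<i$, the bundle $\cO(T_{\ell+j})$ has degree $1$ on it if $S_j=S_i$, and degree $0$ otherwise. The top homology of $Y_{i-1}$ is generated by $[Y_{i-1}]$, so
\[
f_{i*}\bigl(c_1(\Lambda_{\ell+i})\cap[Y_i]\bigr)=\bigl(d_{S_i}-\#\{j<i\mid S_j=S_i\}\bigr)[Y_{i-1}].
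\]
The bundles $\Lambda_{\ell+j}$ with $j<i$ are pulled back from $Y_{i-1}$. If $S$ occurs $k_S$ times in $\mathbf S$, the projection formula therefore gives
\[
\langle e(\se^*E_\ell),[Y]\rangle=\prod_S d_S(d_S-1)\cdots(d_S-k_S+1).
\]
Since $\sum_Sk_S=d$, inequality \eqref{E:deficit} shows that $k_S>d_S\ge0$ for some $S$. So the product is zero.

\emph{Step 3: removing the zeroes.}
By Sard's theorem, a generic smooth section of $E_\ell$ has no zero on $K'$ and is transverse to zero on every $V=V_{w,\mathbf S}$. Since $K$ is compact, it has finitely many zeroes on $V$. By Step 2 their signed number is zero. As $V$ is connected, they lie in the interior of an embedded closed $2d$-ball in $V$. In a trivialisation over this ball, the normalised section on the boundary is a map $S^{2d-1}\to S^{2d-1}$ of degree zero. By Hopf's theorem the section can be changed inside the ball to a continuous section without zeroes.

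Doing this for each $V$ gives a continuous nowhere vanishing section of $E_\ell|_K$. Extend it to $W^{\ell+d}$ by Tietze's theorem and approximate it by a smooth section $\sigma$ that is still nowhere zero on $K$. By Sard's theorem again, $\sigma$ can be chosen so that for every $w\in\cF$, with domain $C$, the section $\sigma\circ\se$ is transverse to zero on every stratum of $C[d]$.

Then $\sigma\circ\se$ has no zero on the strata of complex dimension less than $d$. Its zero set in $C[d]$ is thus compact, discrete and made up of plain configurations, which proves a). Finally, a plain lift of $w\in\cF^-$ with no new point on a contracted component lies in the closure of some $O_{\mathbf S}$. So $\se$ maps it into $K$, where $\sigma$ does not vanish. This proves b).
\end{proof}

\begin{lemma}\label{L:local}
Every $w_0\in\bM^0$ has an open neighbourhood $U$ for which there is a constraint $s$, of degree a power of $d!$, such that all elements of $\cM(s,J,0)$ lying over $U$ are domain-stable.
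\end{lemma}
\begin{proof}
Let the domain $C$ of $w_0$ have $q$ irreducible components, and put $k:=2q+1$. Starting from $\cF_0:=\{w_0\}$, apply Lemma \ref{L:key} $k$ times. This gives sections $\sigma_j$ of $E_{(j-1)d}$ and finite sets $\cF_j:=\cF_{j-1}'\subseteq\bM^{jd}$ for $1\le j\le k$. Their pullbacks to $W^{kd}$ form a constraint $s=(\sigma_1,\dots,\sigma_k)$ of degree $(d!)^k$. The elements of $\cM(s,J,0)$ over $w_0$ are exactly those of $\cF_k$.

Suppose that $w_k\in\cF_k$ is not domain-stable. By \eqref{E:lift}, neither are its images $w_j\in\cF_j$. All lifts involved are plain, so the underlying curve of each $w_j$ is $C$. By Lemma \ref{L:key} b), each step from $w_{j-1}$ to $w_j$ puts a point on a component that is contracted by the stabilisation of $w_{j-1}$. Such a component carries at most one marked point of $w_{j-1}$, because the marked points of a stable curve are distinct. So each component can be used in this way at most twice, and $k\le2q$, a contradiction.

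The elements of $\cM(s,J,0)$ that are not domain-stable form a compact set. Its image in $\bM^0$ is closed and does not contain $w_0$. Let $U$ be the complement of this image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:existence}]
Cover the compact space $\bM^0$ by finitely many sets $U_1,\dots,U_r$ as in Lemma \ref{L:local}, with constraints $s_1,\dots,s_r$, and put $s:=s_1\times\dots\times s_r$. Its degree is a power of $d!$. An element $w\in\cM(s,J,0)$ lies over some $U_a$. Forgetting all additional points except those belonging to $s_a$ maps $w$ to an element of $\cM(s_a,J,0)$ over $U_a$, which is domain-stable. By \eqref{E:lift}, so is $w$.
\end{proof}

\subsection{Independence of the choices}

\begin{lemma}\label{L:product}
Let $s$ be stabilising for $J$ and let $s'$ be any constraint. Then $s\times s'$ is stabilising for $J$, and
\[
c(s\times s',J,0)=N(s')\,c(s,J,0).
\]
\end{lemma}
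\begin{proof}
Let $\ell$ and $\ell'$ be the lengths, and let $E'$ be the bundle of $s'$, pulled back to $W^{\ell+\ell'}$. By \eqref{E:lift}, whenever $(\tilde s,J,H)$ is admissible, so is $(\tilde s\oplus\tilde s',J,\pi^*H)$ for \emph{every} section $\tilde s'$ of $E'$ over $W^{\ell+\ell'}$. This proves the first claim. Now choose a regular triple $(\tilde s,J,H)$ joined to $(s,J,0)$ by an admissible path. By the same observation and Lemma \ref{L:generic} d),
\[
c(s\times s',J,0)=c(\tilde s\oplus\tilde s',J,\pi^*H)\qquad\text{for every }\tilde s'.
\]

Put $\cM:=\cM(\tilde s,J,H)$, and let $\mathcal U\subseteq\bM^{\ell+\ell'}(J,\pi^*H)$ be the space of all lifts of elements of $\cM$, with projection $f\colon\mathcal U\to\cM$. It is defined by \eqref{E:CR} and $\tilde s\circ\se=0$. The linearisation of these equations at a lift $w'$ of $w$ is onto, for the following reason. The domain of $w'$ arises from that of $w$ by inserting disjoint trees of spheres on which the map is constant and the perturbation vanishes. On such a tree the linearised operator is the standard $\dbar$ on a trivial bundle, which is onto. Given a right-hand side, solve the equation on the trees and extend the solution arbitrarily. The remaining error can be removed by the regularity of $w$: sections over $w$ extend as constants over the trees, and variations in the stratum of $M^\ell$ lift to the stratum of $M^{\ell+\ell'}$.

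So $\mathcal U$ is a compact thin space of dimension $m+2\ell'$. Choose $\tilde s'$ such that $\tilde s'\circ\se$ is transverse to zero on all strata of $\mathcal U$. Then $(\tilde s\oplus\tilde s',J,\pi^*H)$ is regular. By Lemma \ref{L:thin} a), its moduli space represents the class $e(E')\cap[\mathcal U]$ in $\mathcal U$. Over the top stratum of $\cM$, the map $f$ is a smooth fibre bundle with fibres $C[\ell']$, and $E'$ has Euler number $N(s')$ on each of them. By \eqref{E:top},
\[
f_*\bigl(e(E')\cap[\mathcal U]\bigr)=N(s')[\cM].
\]
The map $\gw$ factors through $f$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:independence}]
Let $s$ and $s'$ both be stabilising for $J$. A permutation of the additional points carries $s\times s'$ to $s'\times s$ and preserves $\gw$ and the orientations. Lemma \ref{L:product} thus gives
\[
N(s')\,c(s,J,0)=N(s)\,c(s',J,0)\quad\text{in }H_m(M\times X^n;\Z).
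\]
This proves independence of $s$, over either coefficient ring. By Lemma \ref{L:generic} a) and d), a stabilising constraint remains stabilising, with the same class, for all nearby pairs $(\omega,J)$. So $\gw_\Sigma(X,A)$ is a locally constant function of the tame pair $(\omega,J)$. The space of $\omega$-tame $J$ is connected, and every path of symplectic forms lifts to a path of tame pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fibrations}]
Let $X^\ell_B$ be the fibre power, with $X^0_B=B$, and put $W^\ell:=M^\ell\times X^\ell_B$. This is a closed manifold. The bundles $L_i$ and the functions $H(\zeta)$ are now defined on the total space $X$, and Hamiltonian vector fields are taken fibrewise. A rational approximation of $[\omega]$ on the total space provides $\Omega$ and $L$.

An element of $\bM^\ell(J,H)$ now includes the point $\beta\in B$ over which the curve lies. Compactness follows from Gromov's theorem in local trivialisations, since $B$ is compact and the area is $\omega(A)$. In all linearisations $\beta$ is varied together with $b$. This adds $\dim_\R B$ to the index, and the orientation of $B$ enters the orientation of the top stratum. In Lemmas \ref{L:key} and \ref{L:local}, all lifts of $w_0$ lie in a single fibre, and the sections are extended from $K$ to the closed manifold $W^{\ell+d}$ as before. The proofs above need no other change.
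\end{proof}

\subsection{The smooth structure}

The following gluing theorem is used. Let $Q$ be a closed manifold with a tame almost complex structure. Consider the marked stable holomorphic maps to $Q$ without automorphisms for which the linearised Cauchy--Riemann operator is onto, when deformations of the marked domain that keep its nodes are allowed.

\begin{quote}
\emph{These maps form an open subset of the space of stable maps, and this subset is a smooth manifold of the expected dimension. The strata, with their usual smooth structures, are submanifolds. The evaluation maps are smooth, and in local charts the maps form a smooth family away from the nodes.}
\end{quote}

This is the sc-Fredholm property of the Cauchy--Riemann section on the polyfold of stable curves, together with the polyfold implicit function theorem \cite{HWZ}. Compatibility of the almost complex structure, assumed there, plays no role in this local statement; compare \cite{Swa}.

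\begin{proof}[Proof of Theorem \ref{T:smooth}]
Embed $\Sigma^\ell$ in some $\PP^a$ so that $H^1(\Sigma^\ell_b,\cO(1))=0$ for all $b$. Extend $H$ to $\PP^a\times X$, and equip $Q:=\PP^a\times X$ with $J^H$. Let $\mathcal P$ be the complex manifold of embedded nodal curves of type $(g,n+\ell)$ in $\PP^a$ with $H^1(\cO(1))=0$. The family defines a holomorphic map $f\colon M^\ell\to\mathcal P$. It is transverse to the strata of $\mathcal P$, because the family is regular.

Let $\mathcal Q$ be the manifold of those maps to $Q$ as in the gluing theorem whose first component lies in $\mathcal P$, and let $q\colon\mathcal Q\to\mathcal P$ be the projection. Local coordinates on $\mathcal P$ can be chosen among the coordinates of the marked points and of the intersection points with sufficiently many general hyperplanes. These intersections are transverse and away from the nodes, so $q$ is smooth.

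Let $(b,u)\in\cM(s,J,H)$ and let $\mathcal P'$ be the stratum containing $f(b)$. The linearised operator at the graph of $u$ in $Q$ is triangular. Its $\PP^a$-component is onto, with kernel $T\mathcal P'$. On this kernel its $X$-component has the form
\[
(\zeta,\xi)\mapsto R\zeta+D_u\xi,\qquad\zeta\in T\mathcal P'.
\]
By regularity this is onto even when $\zeta$ is restricted to the vectors $f_*\dot b$ with $\dot b$ tangent to the stratum of $b$. So the graph lies in $\mathcal Q$. Moreover, for any $\zeta\in T\mathcal P'$ one can solve $R(\zeta-f_*\dot b)+D_u\xi=0$, which shows that $\zeta\in\operatorname{im}f_*+\operatorname{im}q_*$. Since $f$ is transverse to $\mathcal P'$, the maps $f$ and $q$ are transverse at this point.

A neighbourhood of $\cM(s,J,H)$ in $\bM^\ell(J,H)$ is therefore an open subset of a transverse fibre product $M^\ell\times_{\mathcal P}\mathcal Q$. It is a smooth manifold of dimension $m+2\ell$ on which $\se$ and $\gw$ are smooth. The section $s\circ\se$ is transverse to zero, since it is already so along each stratum. Hence $\cM(s,J,H)$ is a compact submanifold without boundary. The orientation of its top stratum extends, because the other strata have codimension at least $2$.
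\end{proof}

\subsection{Comparison with the virtual class}

The proof puts both kinds of perturbation into one equation, as in the comparisons of \cite{AMS} and \cite[Section 6]{Hir}. First recall the chart of \cite[Section 3]{HS}, which is summarised in \cite[Section 2]{Hir}.

One chooses a Hermitian line bundle $L$ with connection whose curvature gives a form taming $J$, and a large integer $p$. These determine a projective space $\PP^a$ and groups $G:=\mathrm{PU}(a+1)\subseteq\mathcal G:=\mathrm{PGL}(a+1)$. One also chooses a $G$-equivariant complex vector bundle $V$ with connection over $\PP^a\times X$, with a bundle map $\langle\cdot\rangle$ from $V$ to the antilinear maps $T\PP^a\to TX$. The \emph{thickening} $\cT$ consists of the following tuples $(C,\iota,u,\eta,\alpha)$.
\begin{itemize}
\item $\iota\colon C\to\PP^a$ is a stable holomorphic map from a marked curve. Forgetting the markings and stabilising gives a contraction $\kappa\colon C\to\bar C$ and an unobstructed embedding of $\bar C$ that spans $\PP^a$.
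\item $u\colon C\to X$ is a smooth map in class $A$, and $\eta\in H^0(C,(\iota,u)^*V)$ satisfies
\begin{equation}\label{E:thick}
\dbar_Ju+\langle\eta\rangle\circ d\iota=0 .
\end{equation}
\item $\alpha\in H^1(C,\cO_C)$ satisfies $\exp\alpha=\iota^*\cO(1)\otimes\mathfrak L^{-p}$ in $\mathrm{Pic}(C)$, where $\mathfrak L:=\kappa^*\omega_{\bar C}\otimes u^*L^{\otimes3}$.
\end{itemize}
On the spheres contracted by $\kappa$ the map $u$ is holomorphic of area zero, so $u$ and $\eta$ are constant there. Further open conditions are imposed. They include $H^1(C,(\iota,u)^*V)=0$ and the surjectivity of the linearisation of \eqref{E:thick} in $(u,\eta)$. The space $\cT$ is an oriented topological manifold, and its projection to the manifold of the maps $\iota$ is a topological submersion.

The equations $\eta=0$ and $\alpha=0$ say that $u$ is holomorphic and that $\iota$ is given by a projective basis of $H^0(\mathfrak L^p)$. These bases, the \emph{framings}, form a principal $\mathcal G$-bundle over the space of stable maps. There is a $G$-equivariant map $\lambda\colon\cT\to\mathcal G/G\cong\mathfrak{su}(a+1)$ which on framings is the restriction of a $\mathcal G$-equivariant map. The \emph{obstruction section} is $\mathfrak s:=(\eta,\alpha,\lambda)$. Its zero set modulo $G$ is the space of stable maps, and the virtual class is $[\cT/G,\mathfrak s]$, formed with the rational fundamental class of the orbifold $\cT/G$. Orientations come from the determinant lines of Cauchy--Riemann operators and from complex structures, the Lie algebra of $G$ cancelling the summand $\mathfrak{su}(a+1)$. Thus a regular curve counts with its usual orientation.

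If $A=0$ and $g\le1$, one instead takes $\bar C=C$ and twists $\omega_C$ by the $n$ marked points. The proof below then applies with the constraint of length $0$.

\begin{proof}[Proof of Theorem \ref{T:comparison}]
Let $s$ be a stabilising constraint of length $\ell$, with bundle $E$ and degree $N\ne0$, that satisfies the hypothesis of Lemma \ref{L:generic} b).

\emph{Step 1: constraining the chart.}
Let $\cT^\ell$ be the thickening for curves with $n+\ell$ marked points equipped with a stabilisation map $\phi\colon C\to\Sigma^\ell_b$, $b\in M^\ell$. It is obtained from $\cT$ by taking the fibre product with $M$ over $\DM_{g,n}$, and then passing $\ell$ times to the universal curve. It is again an oriented topological manifold. Indeed, the space of stable maps $\iota$ with $n+\ell$ points maps to $\DM_{g,n+\ell}$ submersively on strata, while $M^\ell\to\DM_{g,n+\ell}$ is transverse to the strata.

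The projection $f\colon\cT^\ell/G\to\cT/G$ is proper. Over a dense open subset it is a fibre bundle whose fibre consists of $\delta$ copies of $C[\ell]$, with $C$ smooth, and $E$ has Euler number $N$ on each copy. Hence $f_*(e(E)\cap[\cT^\ell/G])=\delta N[\cT/G]$. Consider the class
\[
\gamma:=[\cT^\ell/G,\;\mathfrak s\oplus(s\circ\se)]\in H_m(\cM(s,J,0);\Q).
\]
By the projection formula, $f_*\gamma$ is $\delta N$ times the virtual class. It remains to show that $\gw_*\gamma=c(s,J,0)$. The class $\gamma$ depends only on a neighbourhood of the zero set. So from now on only stable domains $C=\Sigma^\ell_b$ are considered. On this part $G$ acts freely, because the image of $\iota$ is connected and spans $\PP^a$.

\emph{Step 2: a thin cobordism.}
Let $(H_t)_{t\in\R}$ be a small smooth path in $\cH^\ell$ with $H_t=0$ for $t\le0$ and $H_t=H$ for $t\ge1$. Let $\widehat\cT$ be the space of tuples $(t,b,\iota,u,\eta,\alpha)$ as above, with domain $\Sigma^\ell_b$ and $H^1((\iota,u)^*V)=0$, in which \eqref{E:thick} is replaced by
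\begin{equation}\label{E:both}
(du+X_{H_t})^{0,1}+\langle\eta\rangle\circ d\iota=0 .
\end{equation}
For $t\le0$ keep only the tuples in $\cT^\ell$; this removes a closed set. For $t>0$ the map $u$ need not be constant on the spheres contracted by $\kappa$, but all the data still make sense.

The graphs of $(\iota,u,\eta)$ are holomorphic curves in the product of $\Sigma^\ell$ with the total space of $V$, for an almost complex structure that depends smoothly on $t$. So $\widehat\cT$ is locally compact. Its strata are regular for $t\le0$ by the definition of $\cT$. For $t>0$ the argument of Lemma \ref{L:generic} b) applies to \eqref{E:both}, since the domain is a fibre of $\Sigma^\ell$. Thus, for generic $H$ and a generic path, $(s,J,H)$ is regular and $\widehat\cT/G$ is a thin space on which $t$ has $0$ and $1$ as regular values.

\emph{Step 3: extending the obstruction section.}
A point of $\widehat\cT$ with $\eta=0$ and $\alpha=0$ is a domain-stable element $w\in\bM^\ell(J,H_t)$ together with a projective basis of $H^0(\mathfrak L^p)$. Here $\kappa$ is determined by $w$: it is the stabilisation of the unmarked curve in which the components of area zero are treated as constant. Let $\mathcal N$ be a small open neighbourhood of $\{0\}\times\cM(s,J,0)$ in the space of pairs $(H',w)$ with $w\in\bM^\ell(J,H')$. On $\mathcal N$, the bundle $\mathfrak L^p$ is still very ample on $\bar C$ and has no first cohomology. So the framings form a principal $\mathcal G$-bundle over $\mathcal N$. By compactness, the path can be chosen so small that all the spaces $\cM(s,J,H_t)$ lie in $\mathcal N$. Remove from $\widehat\cT$ the closed set of points with $\eta=0$ and $\alpha=0$ that do not lie over $\mathcal N$.

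A $\mathcal G$-equivariant map from the framings to $\mathcal G/G$ is a section of a bundle with fibre the Euclidean space $\mathcal G/G$. So $\lambda$ extends $\mathcal G$-equivariantly from the framings with $t\le0$ to all framings. It is now defined on the closed set $\{t\le0\}\cup\{\eta=0,\alpha=0\}$. By Tietze's theorem and averaging it extends $G$-equivariantly to $\widehat\cT$. The section
\[
\sigma:=(\eta,\alpha,\lambda,s\circ\se)
\]
over $\widehat\cT/G$ has as its zero set the union of the spaces $\cM(s,J,H_t)$, which is proper over $\R$. By Lemma \ref{L:thin} b), $\gw_*\gamma=\gw_*\gamma_1$, where $\gamma_1\in H_m(\cM(s,J,H);\Q)$ is the class of $\sigma$ on the slice $t=1$.

\emph{Step 4: the class at $t=1$.}
By \eqref{E:top}, $\gamma_1$ can be computed on the top stratum of $\cM(s,J,H)$. There $\eta$ is transverse to zero, because $(s,J,H)$ is regular. On $\{\eta=0\}$ the map $\iota$ varies freely, and $\iota\mapsto\iota^*\cO(1)$ is a submersion to the Picard variety. So $\alpha$ is transverse to zero on $\{\eta=0\}$. On $\{\eta=0,\alpha=0\}/G$, the map $\lambda$ identifies each fibre over $\bM^\ell(J,H)$ with $\mathcal G/G$. Finally, $s\circ\se$ is transverse to zero on $\bM^\ell(J,H)$ by regularity. In local coordinates $\sigma$ is therefore a linear projection, and the orientation it induces on its zero set is the one from Lemma \ref{L:generic} c). Hence $\gamma_1=[\cM(s,J,H)]$, and $\gw_*\gamma=c(s,J,H)=c(s,J,0)$.
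\end{proof}

\subsection{Optimality of the coefficient ring}

Non-integral three-point invariants appear already in Jinzenji's computations for hypersurfaces of general type \cite{Jin}. The examples below use the localisation method of \cite{Kon}.

\begin{proof}[Proof of Proposition \ref{P:sharp}]
It suffices to treat $d=p$. For $d>p$, take the product with a sphere of area $d-p$, add the class of this sphere to $A$, and multiply each insertion by the class dual to a point of the sphere. By the product formula of \cite{HS} the invariant does not change.

Let $r\ge3$ and $e:=(r-2)(p-1)$. Form the bundles of lines
\[
P:=\PP(\cO\oplus\cO(-1))\to\PP^e,\qquad X:=\PP(\cO\oplus\cO_P(-1)^{\oplus r})\to P,
\]
and identify $P$ with the section $\PP(\cO)\subseteq X$. Let $h_0$, $h$, $h_1$ be the first Chern classes of $\cO_{\PP^e}(1)$, $\cO_P(1)$, $\cO_X(1)$. They are nef, and every curve in $X$ has positive degree with respect to one of them. As $X$ is toric, $h_0+h+h_1$ is ample; let $\omega$ be a K\"ahler form in this class. A fibre of $P\to\PP^e$ has degrees $(0,1,0)$. Let $A$ be $p$ times its class, so that $\omega(A)=p$.

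A nonconstant component of a genus $0$ stable map in class $A$ has degrees $(0,j,0)$ with $j>0$. On it $\cO_X(-1)$ is trivial and has no nonzero map to $\cO_P(-1)$, so the component lies in a fibre of $P\to\PP^e$. The unmarked moduli space is thus a bundle over $\PP^e$ with fibre $\bM_{0,0}(\PP^1,p)$. It is smooth of dimension $e+2p-2=r(p-1)$, its tangent spaces are the kernels of the linearised operators, and its obstruction bundle is $\mathrm{Ob}^{\oplus r}$, where $\mathrm{Ob}$ has fibre $H^1(C,u^*\cO_P(-1))$ and rank $p-1$. In this situation the virtual class is the Euler class of the obstruction bundle \cite[Section 3.1]{Hir}. By the divisor axiom,
\[
\langle h,h,h\rangle_{0,3,A}=p^3I_r,\qquad I_r:=\int e(\mathrm{Ob})^r .
\]

The family is associated with a circle action on $\PP^1$ for which $\cO(-1)$ has weights $0$ and $\pm1$ at the two fixed points. So $I_r$ is the equivariant integral of $e(\mathrm{Ob})^r$ over $\bM_{0,0}(\PP^1,p)$, with the equivariant parameter set to $1$. A fixed map consists of constant components and of covers $z\mapsto z^j$. By the normalisation sequence, $\mathrm{Ob}$ restricted to a fixed component $\Gamma$ is filtered by line bundles with rationally trivial Chern class. Their weights are $\pm i/j$, $0<i<j$, for each cover of degree $j$, and otherwise $0$ or $\pm1$. Let $a_\Gamma$ be the product of these weights. Localisation gives
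\[
I_r=\sum_\Gamma c_\Gamma\,a_\Gamma^r,
\]
where the finitely many numbers $c_\Gamma\in\Q$ do not depend on $r$. The cover $z\mapsto z^p$ is an isolated fixed point, so $c_\Gamma\ne0$ there, and $a_\Gamma=\pm(p-1)!/p^{p-1}$. On every other fixed component all covers have degree less than $p$, so the denominator of $a_\Gamma$ is prime to $p$. Hence the $p$-adic valuation of $I_r$ tends to $-\infty$ as $r\to\infty$.
\end{proof}

\end{document}
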